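# Universality for spaces of tight contact structures and Legendrian links in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite connected complex is a homotopy retract of the space of contact structures isotopic to a Stein fillable structure on some closed irreducible 3-manifold. The same holds for the classifying space of its contactomorphism group, and for a space of Legendrian links in the standard 3-sphere. All these families are formally trivial. In particular, every finitely presented group is a retract of the contact mapping class group of a tight contact 3-manifold.

## 1. Introduction

Contact structures are cooriented, and spaces of maps carry the $C^\infty$ topology. For a closed contact 3-manifold $(M,\xi)$, let $\Xi(M,\xi)$ be the space of contact structures isotopic to $\xi$, and let $\mathrm{Cont}(M,\xi)$ be the contactomorphism group. For a Legendrian link $L\subset(S^3,\xi_{\rm std})$, let $\mathrm{Leg}(L)$ be its component in the space of parametrised Legendrian embeddings. We replace these spaces by CW models when convenient.

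Geiges and Gonzalo [GG] observed that very little was known about the topology of $\Xi(M,\xi)$. They found an infinite cyclic subgroup of its fundamental group for torus bundles. The main results since then, in the tight three-dimensional case, are the following.

* **Fundamental groups.** Bourgeois [B] and Muñoz-Echániz [ME] detected loops by Floer theory. The group $\pi_1\Xi$ was computed for $S^1\times S^2$ [DG], for $T^3$ [GK] and for Legendrian circle bundles [GM].
* **Homotopy types.** Eliashberg and Mishachev [EM] treated $S^3$. Fernández, Martínez-Aguinaga and Presas [FMP] treated $S^1\times S^2$, standard handlebodies and Legendrian circle bundles with boundary. The answers are $S^2$, its free loop space, or a point.
* **Formally trivial classes.** Fernández and Muñoz-Echániz [FME] found formally trivial contact mapping classes of infinite order on connected sums.
* **Legendrian links.** Kálmán [K] found essential loops that are smoothly trivial, and Casals and Gao [CG] detected non-abelian groups of loops. Homotopy types are known for certain unknots, cables and Seifert fibred links [FMP, FM]. Martínez-Aguinaga [MA] showed that for knots the map to smooth embeddings is never onto on $\pi_k$ for $k\ge3$.

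We show that in general these spaces are as complicated as arbitrary finite complexes. Call $X$ a *homotopy retract* of $Z$ if there are maps $X\to Z\to X$ whose composite is homotopic to the identity.

**Theorem.** *Let $X$ be a finite connected simplicial complex. There are a closed irreducible graph manifold $M$, a Stein fillable (hence tight) contact structure $\xi$ on $M$, and a Legendrian link $L\subset(S^3,\xi_{\rm std})$ such that $X$ is a homotopy retract of each of*

$$\text{(a) } \Xi(M,\xi),\qquad \text{(b) } B\mathrm{Cont}(M,\xi),\qquad \text{(c) } \mathrm{Leg}(L).$$

*The map $X\to\Xi(M,\xi)$ is null-homotopic in the space of plane fields, and the map $X\to B\mathrm{Cont}(M,\xi)$ factors through it. The map $X\to \mathrm{Leg}(L)$ is null-homotopic through formal Legendrian embeddings, and in particular through smooth embeddings. The group $\mathrm{Diff}_0(M)$ is contractible.*

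**Corollary.** *For suitable $(M,\xi)$ and $L$ as in the theorem, the following hold.*

1. *Any given finitely presented group is a retract of $\pi_1\Xi(M,\xi)$, of $\pi_0\mathrm{Cont}(M,\xi)$ and of $\pi_1\mathrm{Leg}(L)$.*
2. *For a single $(M,\xi)$, the kernel of $\pi_0\mathrm{Cont}(M,\xi)\to\pi_0\mathrm{Diff}(M)$ contains every finitely presented group.*
3. *For $k\ge2$, any given finitely generated abelian group is a direct summand of $\pi_k\Xi(M,\xi)$ and of $\pi_k\mathrm{Leg}(L)$, consisting of formally trivial classes. These homotopy groups can also be infinitely generated.*
4. *The identity component of $\mathrm{Cont}(M,\xi)$ can have non-zero rational homology in every even degree, although $\mathrm{Diff}_0(M)$ is contractible.*

*Proof.* For (1), take a presentation complex. For (2), apply this to Higman's finitely presented group that contains all finitely presented groups [Hi]. Mapping classes coming from $\pi_1\Xi$ are smoothly trivial. For (3), take a Moore space or $S^1\vee S^k$. For (4), take $X=S^3$ and pass to loop spaces in (b). ∎

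As far as I know, not even one essential but formally trivial sphere of dimension at least two was previously known, either of tight contact structures on a 3-manifold or of Legendrian links in the standard $S^3$.

**Idea of the proof.** To each vertex of $X$ we assign a *switch*. This is a Legendrian link in which one can destabilise either a distinguished component ("on") or all the other components ("off"), but not both. Stabilisations can move between the summands of a connected sum [EH2], so connected sums express conditions of the form "at least one". We impose that at least one switch is on, and that in every non-face of $X$ at least one switch is off. The allowed states are then the simplices of $X$. Such systems of switches are familiar from reconfiguration problems [HD].

This gives a family of Legendrian links parametrised by $X$, and Legendrian surgery turns it into a family of contact structures. To map back to $X$, we record which switches a contact structure shows to be on. Each of these is an open condition, so the map comes from a partition of unity. No parametric convex surface theory is needed.

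## 2. Standard tools

Besides Gray stability, the Legendrian neighbourhood theorem and the JSJ decomposition, we use the following results.

**(T1) Convex surfaces** [Gi1, Ho]. A compact surface with Legendrian boundary of negative twisting can be made convex. Any singular foliation divided by its dividing set $\Gamma$ can be realised as the characteristic foliation (*flexibility*). A closed curve $c$ is *non-isolating* if it is transverse to $\Gamma$ and every component of its complement meets $\Gamma$. Such a curve can be made Legendrian with twisting $-\frac12\#(c\cap\Gamma)$.

A convex annulus in a tight manifold has no contractible closed dividing curve. If its boundary components have different negative twistings, it contains a bypass along the more negative one (*imbalance principle*).

**(T2) Stabilisations.** Say that an open set $B$ *contains a positive zigzag* of an oriented Legendrian knot $\Lambda$ if $\Lambda$ is obtained by a positive stabilisation performed inside $B$. Reversing the orientation of $\Lambda$ changes the sign of a zigzag. Every neighbourhood of a bypass along $\Lambda$ contains a zigzag of $\Lambda$ [EH1].

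A long Legendrian unknot in standard $\mathbb R^3$ whose contact framing is one less than that of a Legendrian line is a stabilisation of the line, up to compactly supported isotopy. This is [EF]; see [FT] for the passage to long knots.

**(T3) Stein domains** [E1; GS, Ch. 11]. A Stein structure extends over 1-handles, and over 2-handles attached along Legendrian knots with framing one less than the contact framing. The boundary is tight. The tight contact structure on $S^3$ is unique [E2].

**(T4) The slice–Bennequin inequality** [AM, LM; GS, §11.4]. Let $F$ be a connected oriented surface in a Stein domain $W^4$, bounded by a non-empty Legendrian link in $\partial W$. Let $e(F)$ be its normal Euler number relative to the contact framing. Then
$$e(F)\le-\chi(F).$$
This is the adjunction inequality for the closed surface obtained by attaching Stein 2-handles along $\partial F$.

**(T5) Spaces of surfaces** [Ha, Theorems 1 and 2]. Let $T$ be an incompressible torus in a compact orientable irreducible 3-manifold, and suppose it is not the fibre of a fibration over $S^1$. Then the space of submanifolds isotopic to $T$ is weakly contractible. If $M$ is closed, orientable, Haken and not Seifert fibred, then $\mathrm{Diff}_0(M)$ is contractible.

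## 3. The switch

The following link is a stabilisation of one of the twisted copies studied by Dalton, Etnyre and Traynor [DET].

**Lemma 1.** *Let $h\le-3$ and $m\ge1$. In $(S^3,\xi_{\rm std})$ there are an oriented Legendrian link $\Lambda_0\cup\dots\cup\Lambda_m$, a further Legendrian knot $R$, and open sets $B_0,\dots,B_m$ with the following properties.*

1. *As an unoriented smooth link, $\Lambda_0\cup\dots\cup\Lambda_m\cup R$ consists of parallel copies of an $h$-framed unknot. Moreover*
$$tb(\Lambda_0)=h+1,\qquad tb(\Lambda_j)=h-2\quad(j\ge1),\qquad tb(R)=h-1.$$
2. *Each $B_j$ contains a positive zigzag of $\Lambda_j$, and $\overline{B_j}$ meets no other $\Lambda_l$. The sets $\overline{B_1},\dots,\overline{B_m},R$ are pairwise disjoint.*
3. *There is an embedded tree, disjoint from all the $\overline{B_j}$, that meets $\Lambda_0\cup\dots\cup\Lambda_m$ exactly in its leaves $q_j\in\Lambda_j$, $0\le j\le m$.*

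The set $B_0$ is allowed to meet $R$ and the other $B_j$.

*Proof.* Let $N$ be a standard neighbourhood of a Legendrian unknot with $tb=h+2$. Stabilise its core inside a small ball $B_0$ to obtain $\Lambda_0$. Let $N_0\subset\operatorname{int}N$ be a thin standard neighbourhood of $\Lambda_0$.

By flexibility, arrange that $\partial N$ and $\partial N_0$ are ruled by $h$-framed longitudes. The ruling curves have twisting $-2$ on $\partial N$ and $-1$ on $\partial N_0$. Choose a radial arc from a point $q_0\in\Lambda_0$ to $\partial N$, away from $\overline{B_0}$. It crosses $N\setminus\operatorname{int}N_0\cong T^2\times[0,1]$ in a vertical segment.

In $T^2\times[0,1]$ choose $m$ disjoint vertical annuli that miss this segment and have ruling curves as boundaries. Let $\Lambda_1,\dots,\Lambda_m$ be their boundary curves on $\partial N$. Let $R$ be a ruling curve of $\partial N_0$ that misses the annuli. Then (1) holds.

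Make the annuli convex. By the imbalance principle, the $j$th annulus contains a bypass $D_j$ along $\Lambda_j$. Since the twisting is $-2$, the bypass meets $\Lambda_j$ in a proper subarc. Choose $q_j\in\Lambda_j\setminus D_j$. Join $q_1,\dots,q_m$ and the end of the radial arc by a tree outside $N$. For $j\geq1$, let $B_j$ be a sufficiently small neighbourhood of $D_j$. By (T2) it contains a zigzag. Finally, orient each component so that its zigzag is positive. ∎

## 4. Removing a zigzag in families

Suppose that a knot has $k$ positive zigzags. We need to interpolate coherently between the $k$ ways of removing one of them, while using only the sets $B_j$ that are currently available. Put
$$P_k=\{t\in[0,1]^k:\ \max_j t_j=1\}.$$
This space is star-shaped about $(1,\dots,1)$, hence contractible.

**Lemma 2.** *Let $\Lambda$ be an oriented Legendrian knot and $U$ a neighbourhood of it. Let $B_1,\dots,B_k$ be disjoint open sets, each containing a positive zigzag of $\Lambda$. There are smooth isotopies $\gamma_{t,s}$, $s\in[0,1]$, depending continuously on $t\in P_k$, such that:*

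1. *$\gamma_{t,0}=\Lambda$;*
2. *$\gamma_{t,1}$ is Legendrian, and its contact framing is one more than that of $\Lambda$;*
3. *$\gamma_{t,s}$ lies in $U\cup\bigcup_{t_j>0}B_j$.*

*Proof.* **Step 1: a model.** On $\mathbb C\times\mathbb R$, with coordinates $(w=re^{i\theta},z)$, use the standard contact form $\alpha=dz-r^2d\theta$ and the orientation it defines. For a function $g$ with $g'>0$, the graph
$$\mathcal L_g=\{w=g'(z)^{-1/2}e^{ig(z)}\}$$
is an embedded Legendrian curve. Its contact framing is the radial direction. For $g=\arctan$ it is the line $w=1+iz$.

Fix a smooth function $\sigma$ with $\sigma=0$ on $(-\infty,-1]$, $\sigma=1$ on $[1,\infty)$, and $\sigma'>0$ in between. Put $\sigma_d(z)=\sigma(z/d)$. Adding $2\pi\sigma(z-z_0)$ to $\arctan z$ lowers the contact framing by one, so by (T2) it stabilises the line. The sign does not depend on $z_0$, and we orient the line so that it is positive.

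Put $z_j=10j$, $I=[0,10k+10]$, $r_0=10k+20$, and
$$g_*(z)=\arctan z+2\pi\sum_{j=1}^k\sigma(z-z_j),\qquad Z_j=\{|z-z_j|\le3,\ r\le r_0\}.$$
Write $\mathcal L_*=\mathcal L_{g_*}$.

By contact dilation, any compact part of the pair ($\mathbb R^3$, positively stabilised line) embeds into $(B_j,\Lambda\cap B_j)$. In particular, a neighbourhood of $(Z_j,\mathcal L_*\cap Z_j)$ does. Number the zigzags in their order along $\Lambda$. The relative Legendrian neighbourhood theorem extends these embeddings along the intervening arcs.

We obtain a contact embedding $\kappa$ of a neighbourhood of $\mathcal L_*|_I\cup\bigcup Z_j$. It sends $Z_j$ into $B_j$, and $\kappa^{-1}(\Lambda)$ is the part of $\mathcal L_*$ in its domain. Choose an open neighbourhood $U'$ of $\mathcal L_*|_I$ with $\kappa(U')\subset U$.

**Step 2: compressing a ribbon.** Let $\mathcal R$ be the union of the horizontal segments joining the $z$-axis to $\mathcal L_*$, for $1\le z\le10k+9$. We construct a contactomorphism $\Psi$, supported in $\{z\in I,\ r<r_0\}$, that fixes $\mathcal L_*$ pointwise, changes $z$ by less than $1$, and maps $\mathcal R$ into $U'$.

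In the coordinates $u+iv=e^{-ig_*(z)}w$ we have
$$\alpha=\bigl(1-g_*'\cdot(u^2+v^2)\bigr)dz-u\,dv+v\,du.$$
The ribbon is given by $v=0$ and $0\le u\le (g_*')^{-1/2}$. Consider the contact Hamiltonian
$$H=v\,b(u,z)\,\beta(v/\eta),$$
where $b$ is a cut-off function equal to $1$ near the ribbon, and $\beta$ is a bump function with $\beta(0)=1$. Its contact vector field satisfies
$$X_H|_{v=0}=\tfrac12\,b\,(1-g_*'u^2)\,\partial_u,\qquad dz(X_H)=H-\tfrac12(uH_u+vH_v)=O(\eta).$$
By the first formula, the flow fixes $\mathcal L_*$ and takes $\mathcal R$ into $U'$ in a time independent of $\eta$. By the second, it changes $z$ by less than $1$ in that time if $\eta$ is small. This gives $\Psi$.

Choose $\varepsilon>0$ such that $\Psi$ maps the horizontal $\varepsilon$-neighbourhood $\mathcal R_\varepsilon$ of $\mathcal R$ into $U'$. For $t\in P_k$ put
$$\Omega_t=\mathcal R_\varepsilon\cup\bigcup_{t_j>0}\{|z-z_j|\le2,\ r\le r_0\}.$$
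Then $\kappa\Psi(\Omega_t)\subset U\cup\bigcup_{t_j>0}B_j$. For small $\varepsilon$, every horizontal slice of $\Omega_t$ is convex.

**Step 3: the family.** Let $\delta\in(0,1)$. Choose a continuous function $d:[0,1]\to[\delta,1]$ with $d(0)=1$ and $d=\delta$ on $[\frac12,1]$. Define
$$E_t=[z_k,\infty)\ \cup\bigcup_{t_j>1/2}\bigl[z_j,\ z_j+(2t_j-1)z_k\bigr],$$
$$g_t(z)=\arctan z+2\pi\sum_{j=1}^k\sigma_{d(t_j)}(z-z_j)-2\pi\,(\sigma_\delta'*\mathbf 1_{E_t})(z).$$
Informally, as $t_j$ grows the $j$th zigzag first shrinks and then travels along the knot. The indicator function $\mathbf 1_{E_t}$ varies continuously in $L^1_{\rm loc}$, so $g_t$ varies continuously in $C^\infty$.

Every left endpoint of a component of $E_t$ is a point $z_j$ with $t_j>\frac12$. This is clear except for $z_k$. If $z_k$ is a left endpoint, then no $j<k$ has $t_j=1$, so $t_k=1$.

A left endpoint $z_j$ contributes $-2\pi\sigma_\delta(z-z_j)$ to $g_t$, which cancels the $j$th term of the sum. A right endpoint $p$ contributes $+2\pi\sigma_\delta(z-p)$. Hence
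$$g_t'\ge(1+z^2)^{-1}.$$
So $\mathcal L_{g_t}$ is defined, and over $I$ it lies in $\{r<r_0\}$.

We have $g_t=g_*$ for $z\le9$, and $g_t=g_*-2\pi$ for $z\ge z_k+1$. Thus $\mathcal L_{g_t}$ agrees with $\mathcal L_*$ outside $[9,z_k+1]$, and its contact framing is one more than that of $\mathcal L_*$.

**Step 4: the support.** We claim that, for small $\delta$, the part of $\mathcal L_{g_t}$ over $[1,10k+9]$ lies in $\Omega_t$. Only heights $z$ at distance more than $2$ from all the $z_j$ with $t_j>0$ need attention.

Within distance $2$ of such a height, $E_t$ has no left endpoint, and hence at most one right endpoint. So locally $g_t-g_*$ equals $0$ or $2\pi\sigma_\delta(z-p)$, modulo $2\pi$. In the first case the point lies on $\mathcal L_*$. In the second case, with $y=(z-p)/\delta$, it is
$$w=\bigl(g_*'(z)+2\pi\delta^{-1}\sigma'(y)\bigr)^{-1/2}e^{i(g_*(z)+2\pi\sigma(y))}.$$
If $\sigma(y)$ is within $\varepsilon/(2\pi r_0)$ of $0$ or $1$, this point is within $\varepsilon$ of the ribbon. Otherwise $\sigma'(y)$ has a positive lower bound independent of $\delta$, and $|w|<\varepsilon$ for small $\delta$. This proves the claim.

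Now interpolate linearly from $\mathcal L_*$ to $\mathcal L_{g_t}$ at each height. The resulting curves are graphs, hence embedded. By convexity of the slices, their moving parts stay in $\Omega_t$. Apply $\kappa\Psi$ and leave the rest of $\Lambda$ unchanged. ∎

## 5. The manifold and the family

We may assume that $X$ is not a simplex, by subdividing it or by replacing a point with a subdivided interval. Let $V=\{1,\dots,|V|\}$ be its vertex set.

A *clause* is either the symbol $0$ or a *non-face*, that is, a non-empty subset $\tau\subset V$ that does not span a simplex. For the clause $c=0$, the notation $i\in c$ means $i\in V$, and $|c|=|V|$. Every vertex lies in some non-face, since $V$ is one.

### 5.1 The manifold

For each $i\in V$ take a standard ball $D^4_i$ with boundary $S^3_i$. Apply Lemma 1 in $S^3_i$, with $h=-i-2$ and with $m$ the number of non-faces containing $i$. Denote the resulting objects by $\Lambda_{i,c}$, $B_{i,c}$, $q_{i,c}$ and $R_i$, where $c$ runs over the clauses containing $i$. The distinguished component is $\Lambda_{i,0}$.

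Choose thin tubular neighbourhoods of the $\Lambda_{i,c}$ that miss $R_i$. Let $T_{i,c}$ be their boundary tori, and let $G_i\subset S^3_i$ be the complement of their interiors. On $T_{i,c}$, let $\lambda$ be the longitude given by the contact framing, and let $\mu$ be the positive meridian.

A Weinstein 1-handle can be attached at two points of an oriented Legendrian link so that the link changes by an oriented band sum along a Lagrangian band. In the model handle with Liouville field
$$2x_1\partial_{x_1}-y_1\partial_{y_1}+\tfrac12(x_2\partial_{x_2}+y_2\partial_{y_2}),$$
the band lies in the plane $\{x_1=y_2=0\}$.

Choose distinct integers $g_c\ge1$, one for each clause. For each $c$, attach $|c|-1$ such handles to join the knots $\Lambda_{i,c}$, $i\in c$, into one knot. Then attach $g_c$ further pairs of handles, where the first of each pair splits the knot and the second rejoins it. Put all the feet very close to the points $q_{i,c}$.

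The result is a connected Stein 1-handlebody with boundary $(Y,\zeta)$. Its boundary contains one Legendrian knot $C_c$ for each clause. For $i\in c$, the set $B_{i,c}$ contains a positive zigzag of $C_c$.

Attach a smooth 2-handle along each $C_c$ **with its contact framing**. Call the resulting 4-manifold $W$, and put $M=\partial W$.

The bands form a Lagrangian cobordism $S_c$ from $\bigsqcup_{i\in c}\Lambda_{i,c}$ to $C_c$. Together with the core of the 2-handle, it forms a surface $\Sigma_c$ of genus $g_c$ with $|c|$ boundary components. The handles belonging to $c$ form a thickening of this surface. Thus
$$W=\bigcup_iD^4_i\ \cup\ \bigcup_c(\Sigma_c\times D^2),\qquad M=\bigcup_iG_i\ \cup\ \bigcup_cO_c,\qquad O_c=\Sigma_c\times S^1,$$
where $G_i$ and $O_c$ meet along $T_{i,c}$. The fibre of $O_c$ is $\mu$.

Let the section $\Sigma_c\times\{\mathrm{pt}\}$ meet $T_{i,c}$ in the curve $\lambda+f_{i,c}\,\mu$. Then
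$$\sum_{i\in c}f_{i,c}=1-\chi(\Sigma_c).\tag{1}$$
Indeed, the left side is the normal Euler number of $\Sigma_c$ relative to the contact framings. The core disc contributes $0$. The Lagrangian surface $S_c$ contributes $-\chi(S_c)=1-\chi(\Sigma_c)$. Equivalently, each band contributes the $+1$ in the formula $tb(K\#K')=tb(K)+tb(K')+1$.

The manifold $G_i$ is Seifert fibred over a planar surface with at least two boundary components. It has one singular fibre, of order $i+2$. Its regular fibre is $\lambda-\mu$ on $T_{i,0}$ and $\lambda+2\mu$ on $T_{i,\tau}$.

All the pieces $G_i$ and $O_c$ have hyperbolic base orbifolds, so their Seifert fibrations are unique. The fibres do not match along any torus. Hence $M$ is an irreducible graph manifold whose JSJ tori are the $T_{i,c}$. It is neither Seifert fibred nor a torus bundle, and no two of its pieces are diffeomorphic. By (T5), $\mathrm{Diff}_0(M)$ is contractible.

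### 5.2 Cancelling curves

This subsection is needed only for part (c). Consider the graph formed by the 0-handles and 1-handles, and choose a spanning tree. For each remaining 1-handle, choose a knot in $Y$ that passes over it once and otherwise passes only over handles of the spanning tree.

Route these knots along the trees of Lemma 1(3). They then form a link $A$ disjoint from all the $C_c$ and all the $\overline{B_{i,c}}$. Make $A$ Legendrian by a $C^0$-small isotopy. Stein 2-handles along $A$ cancel the remaining 1-handles. By (T3), Legendrian surgery on $A$ turns $(Y,\zeta)$ into $(S^3,\xi_{\rm std})$.

### 5.3 The family

Choose disjoint neighbourhoods $U_c$ of the knots $C_c$. Make them so thin that $U_c$ misses all the $R_i$, a neighbourhood of $A$, and every $B_{i,c'}$ with $c'\ne c$. Lemma 2, applied to $C_c$, $U_c$ and the sets $B_{i,c}$, gives isotopies $\gamma^c_{t,s}$ for $t\in P_{|c|}$.

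Let $x\in X$ have barycentric coordinates $(x_i)_{i\in V}$. Put $y_i=x_i/\max_jx_j$ and
$$t_{i,0}(x)=\max(0,\,2y_i-1),\qquad t_{i,\tau}(x)=\max(0,\,1-2y_i).$$
Some $y_i$ equals $1$, and every non-face contains a vertex $i$ with $y_i=0$. So the vectors $t_c(x)=(t_{i,c}(x))_{i\in c}$ define a continuous map
$$\mathbf t:X\longrightarrow\Pi=\prod_cP_{|c|}.$$

The numbers $t_{i,0}(x)$ and $t_{i,\tau}(x)$ are never both positive. By Lemma 1(2) and Lemma 2(3), the knots $\gamma^c_{t_c(x),s}$ are therefore pairwise disjoint. They form a link $C_{x,s}\subset Y$, which equals $\bigcup C_c$ at $s=0$ and is Legendrian at $s=1$. It always misses $A$. It misses $R_i$ whenever $x_i=0$, because then $t_{i,0}(x)=0$.

Let $\nu$ be a fixed standard contact neighbourhood of a Legendrian knot. Thicken $\gamma^c_{t,s}$ to embeddings $\iota^c_{t,s}:\nu\to Y$ such that $\iota^c_{t,1}$ is contact and $\iota^c_{t,0}=\iota^c$ is independent of $t$. To do so, use the neighbourhood theorem at $s=1$, and choose $\iota^c$ with the matching framing. The choices at the two ends extend over $P_{|c|}\times[0,1]$ because $P_{|c|}$ is contractible. By precomposing with a contact contraction of $\nu$, we make all these tubes as thin as we wish.

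Isotopy extension now gives a continuous family of diffeomorphisms $\varphi_{x,s}$ of $Y$ with
$$\varphi_{x,0}=\mathrm{id},\qquad \varphi_{x,s}\circ\iota^c=\iota^c_{t_c(x),s}.$$
Take the generating vector fields to be supported uniformly close to $C_{x,s}$. By compactness, $\varphi_{x,s}$ is then the identity near $R_i$ whenever $x_i=0$.

The contact structures $\varphi_{x,1}^*\zeta$ all equal the standard model on the fixed tubes $\iota^c(\nu)$. Perform one fixed Legendrian surgery in each tube. By Lemma 2(2), the surgery framing is the $\zeta$-contact framing of $C_c$. So we obtain a continuous family of contact structures $\xi_x$ on $M$, each filled by a Stein structure on $W$. By construction,
$$x_i=0\quad\Longrightarrow\quad \xi_x=\xi_{\rm std}\ \text{ near }R_i\subset G_i.\tag{2}$$

Fix $x_0\in X$ and put $\xi=\xi_{x_0}$. Since $X$ is connected, we have a map
$$X\longrightarrow\Xi(M,\xi),\qquad x\longmapsto\xi_x.$$
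Isotopies of $M$ extend over $W$. Hence **every** $\eta\in\Xi(M,\xi)$ is filled by a Stein structure on $W$.

## 6. Witnesses

A simple closed curve $q\lambda+p\mu$ on $T_{i,c}$, with $q>0$, has *slope* $p/q$. Call it *high* if $p/q\ge1$. We give it the framing induced by the torus.

**Definition.** An *$(i,c)$-witness* for $\eta\in\Xi(M,\xi)$ is an $\eta$-Legendrian knot in $\operatorname{int}O_c$ which, with its contact framing, is smoothly isotopic within $O_c$ to a high curve on $T_{i,c}$.

Having an $(i,c)$-witness is an open condition on $\eta$. Indeed, the Gray isotopy to a nearby contact structure is close to the identity, so it keeps a given witness in $\operatorname{int}O_c$.

**Lemma 3 (every clause has a witness).** *For every $\eta\in\Xi(M,\xi)$ and every clause $c$, there is an $(i,c)$-witness for some $i\in c$.*

*Proof.* Write $\Sigma=\Sigma_c$, $\chi=\chi(\Sigma)$ and $k=|c|$. We may change $\eta$ by isotopies supported in $\operatorname{int}O_c$. The first part of the proof is Giroux's normalisation of contact structures with negative twisting [Gi2].

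A fibre of $O_c$ bounds a disc $\{\mathrm{pt}\}\times D^2\subset W$. By (T4), whenever a fibre is Legendrian, its twisting relative to the product framing is at most $-1$. Let $-n\le-1$ be the largest twisting that can be achieved by our isotopies. We may then assume that
$$\eta=\ker(\cos n\theta\,dx-\sin n\theta\,dy)$$
over a neighbourhood of a disc $D\subset\operatorname{int}\Sigma$.

Choose disjoint arcs with ends on $\partial D$ which, together with $D$, form a spine of $\Sigma$. Make the vertical annuli over these arcs convex, relative to a neighbourhood of their boundary. Each boundary circle carries $2n$ endpoints of the dividing set.

Suppose that fewer than $2n$ dividing arcs cross one of these annuli. Then some core circle meets the dividing set in fewer than $2n$ points. It is non-isolating, since there are dividing arcs on both sides of it. Making it Legendrian contradicts the maximality of $-n$. So each dividing set consists of $2n$ crossing arcs.

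By flexibility, each annulus can be ruled by Legendrian circles parallel to its boundary. A transverse contact vector field, chosen to be a translation near $D\times S^1$, spreads this ruling over a neighbourhood of the annulus. After an isotopy, $\eta$ is therefore tangent to the fibres over a regular neighbourhood $\Sigma'$ of the spine. Sending a point to the projection of its contact plane gives a contact map
$$\Sigma'\times S^1\longrightarrow ST^*\Sigma',$$
which is an $n$-fold covering on each fibre.

Lift each boundary curve of $\Sigma'$ to $ST^*\Sigma'$ by its outward conormal, and take the preimage under this covering. For each $i\in c$ this gives a Legendrian multicurve $\ell_i$ on a torus parallel to $T_{i,c}$, of degree $n$ over the base curve. The contact planes are tangent to the torus along $\ell_i$. So the contact framing of $\ell_i$ is the torus framing. Write
$$[\ell_i]=n(\lambda+f_{i,c}\,\mu)+p_i\mu,\qquad p_i\in\mathbb Z.$$

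We claim that $\sum p_i=\chi$. Orient $\Sigma$ so that the curves $\lambda+f_{i,c}\mu$ form its oriented boundary. By the Poincaré–Hopf theorem, the conormal lifts sum in $H_1(ST^*\Sigma')$ to $\chi$ times the anticlockwise fibre. The preimage of a fibre is a single fibre, so it remains to check that $\mu$ is anticlockwise.

The piece $O_c$ has the boundary orientation $(\mu,\lambda)$ of the solid tori it replaces. So it is oriented as the base times $-\mu$. The contact orientation of $ST^*\Sigma'$ is the base times the clockwise fibre. Hence $\mu$ is anticlockwise, which proves the claim.

The components of $\ell_i$ have slope $a_i=f_{i,c}+p_i/n\in\frac1n\mathbb Z$. Using (1) and $-\chi=k+2g_c-2\ge k$, we get
$$\sum_{i\in c}a_i=1-\chi+\frac\chi n=1+(-\chi)\Bigl(1-\frac1n\Bigr)>k\Bigl(1-\frac1n\Bigr).$$
So some $a_i$ exceeds $1-\frac1n$, and therefore $a_i\ge1$. Any component of this $\ell_i$ is a witness. ∎

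**Lemma 4 (exclusion).** *Suppose that $\eta\in\Xi(M,\xi)$ has an $(i,0)$-witness. Then:*

1. *$\eta$ has no $(i,\tau)$-witness for any non-face $\tau\ni i$;*
2. *$\eta$ does not agree with $\xi_{\rm std}$ near $R_i$.*

*Proof.* (1) Suppose that both witnesses exist. They lie in the disjoint pieces $O_0$ and $O_\tau$, so they can be moved to high curves simultaneously. After an isotopy of $\eta$, we thus have a Legendrian link in $\operatorname{int}G_i\subset S^3_i$. It consists of cables of $\Lambda_{i,0}$ and $\Lambda_{i,\tau}$, of slopes $a\ge1$ and $a'\ge1$, whose contact framings are the torus framings.

Replace each cable by several Legendrian push-offs, so that both wind the same total number $Q\geq1$ of times longitudinally. Orient the two cables in opposite directions, and call the resulting link $J$. Put
$$h=-i-2,\qquad P=Qa>0,\qquad P'=Q(a'-1)\ge0.$$
By Lemma 1(1), the total linking number in $S^3_i$ of $J$ with its framing push-off is
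$$Q^2(h+1+a)+Q^2(h-2+a')-2Q^2h=Q(P+P').\tag{3}$$

Relative to the framing $h+1$ of $\Lambda_{i,0}$, the first cable is the closed positive braid $(\sigma_1\cdots\sigma_{Q-1})^P$. Relative to the framing $h-1$ of $\Lambda_{i,\tau}$, the second is $(\sigma_1\cdots\sigma_{Q-1})^{P'}$. Resolve all the braid crossings by $(P+P')(Q-1)$ oriented band moves. This leaves $Q$ parallel copies of each companion knot, with framings $h+1$ and $h-1$ respectively.

The two companions cobound an annulus that induces the framing $h$ on both. Push it into $D^4_i$. Its normal Euler number relative to the framings $h+1$ and $h-1$ is $1-1=0$. So the parallel copies bound $Q$ disjoint annuli.

Together with the bands, these annuli form an oriented surface $F\subset D^4_i\subset W$ with
$$\partial F=J,\qquad -\chi(F)=(Q-1)(P+P').$$
It is connected because $P>0$. Its relative normal Euler number is given by (3). Now (T4) says that $Q(P+P')\le(Q-1)(P+P')$, which is false.

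(2) Suppose that $\eta=\xi_{\rm std}$ near $R_i$. Move the $(i,0)$-witness to a high curve just inside $G_i$, keeping a neighbourhood of $R_i$ fixed. The knot $R_i$ is Legendrian with framing $h-1$.

Choose any non-face $\tau\ni i$. In $S^3_i$, outside the solid torus around $\Lambda_{i,0}$, the framed knot $R_i$ is isotopic to the curve of slope $1$ on $T_{i,\tau}$. The construction of $F$ above used only the framed link type in $S^3_i$. It therefore gives the same contradiction. ∎

## 7. Proof of the theorem

### Part (a)

For $\eta\in\Xi(M,\xi)$ put
$$S(\eta)=\{i\in V:\ \eta\text{ has an }(i,0)\text{-witness}\}.$$
This set is non-empty, by Lemma 3 for the clause $0$. If it were a non-face $\tau$, then Lemma 3 for the clause $\tau$ would contradict Lemma 4(1). So $S(\eta)$ always spans a simplex of $X$.

The open sets $\mathcal U_i=\{\eta:i\in S(\eta)\}$ cover the metrisable space $\Xi(M,\xi)$. Choose a subordinate partition of unity $(\rho_i)_{i\in V}$. Taking its values as barycentric coordinates defines a continuous map
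$$\rho:\Xi(M,\xi)\longrightarrow X.$$

If $x_i=0$, then $i\notin S(\xi_x)$, by (2) and Lemma 4(2). Hence $\rho(\xi_x)$ lies in the smallest closed simplex containing $x$. The straight-line homotopy joins $x\mapsto\rho(\xi_x)$ to the identity of $X$. This proves (a).

### Part (b)

Let $\mathcal J$ be the space of submanifolds of $M$ isotopic to $\bigcup T_{i,c}$. By uniqueness of the JSJ decomposition, $\mathrm{Diff}(M)$ acts on $\mathcal J$. The space $\mathcal J$ is weakly contractible: apply (T5) to one torus at a time, cutting along the previous ones.

An orientation-preserving diffeomorphism that preserves $\bigcup T_{i,c}$ preserves every piece, since no two pieces are diffeomorphic. So it preserves every $T_{i,c}$, together with its orientation and the two fibre directions on it. The two fibres form a basis of $H_1(T_{i,c})$, so the diffeomorphism acts on this group by $\pm1$. It therefore preserves slopes and takes witnesses to witnesses.

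Now consider a bundle with fibre $(M,\xi)$ and structure group $\mathrm{Cont}(M,\xi)$ over a CW complex $Z$. The associated bundle with fibre $\mathcal J$ has a section, which is a continuous choice of JSJ tori in the fibres.

Identify the fibre over $z$ with $M$ so that these tori become the standard ones and the contact structure becomes some $\eta\in\Xi(M,\xi)$. Put $S(z)=S(\eta)$. By the invariance of witnesses just noted, this does not depend on the identification. Such identifications can locally be chosen continuously, so the sets $\{z:i\in S(z)\}$ are open. A partition of unity gives a map $Z\to X$, as in (a).

Any two choices of section and partition of unity extend to choices over $Z\times[0,1]$. So the homotopy class of this map depends only on the bundle, and it is natural under pull-back. The universal bundle gives a map $B\mathrm{Cont}(M,\xi)\to X$.

By Gray stability, the tautological family over $\Xi(M,\xi)$ is such a bundle. For the constant choice of tori, its map to $X$ is $\rho$. Hence the composite
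$$X\to\Xi(M,\xi)\to B\mathrm{Cont}(M,\xi)\to X$$
is homotopic to the identity. This proves (b).

### Part (c)

Perform Legendrian surgery on the link $A\subset Y$ of §5.2, in tubes disjoint from all the $U_c$ and $B_{i,c}$. The result is $(S^3,\xi_{\rm std})$. Let $A'$ be the Legendrian link formed by the cores of the new solid tori. Put
$$L_x=C_{x,1}\cup A',\qquad L=L_{x_0}.$$
This defines a map $X\to\mathrm{Leg}(L)$.

The standard neighbourhoods of a parametrised Legendrian link form a weakly contractible space, so we can choose them continuously over $\mathrm{Leg}(L)$. In each link, perform Legendrian surgery on the components corresponding to the $C_c$. On the components corresponding to $A'$, perform the inverse of the surgery above.

This gives a bundle with fibre $(M,\xi)$ over $\mathrm{Leg}(L)$, and hence a map $\mathrm{Leg}(L)\to X$. The diffeomorphisms $\varphi_{x,1}$ identify the pull-back of this bundle to $X$ with the family $(M,\xi_x)$. By naturality, the composite $X\to\mathrm{Leg}(L)\to X$ is homotopic to the identity. This proves (c).

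### Formal triviality

Let $\mathcal P(\cdot)$ denote the space of cooriented plane fields. Restriction to the fixed tubes $\iota^c(\nu)$ is a fibration
$$\mathcal P(Y)\longrightarrow\prod_c\mathcal P(\nu).$$
Let $\mathcal F$ be its fibre over the standard contact structures. Our fixed surgery defines a map $\mathcal F\to\mathcal P(M)$, which sends $\varphi_{x,1}^*\zeta$ to $\xi_x$.

The plane fields $(\iota^c_{t,s})^*\zeta$ define a homotopy $\Pi\times[0,1]\to\prod_c\mathcal P(\nu)$. This makes sense on all of $\Pi$, because it does not require the moving tubes to be disjoint. Lift it to $\mathcal P(Y)$, starting from the constant map $\zeta$. At $s=1$ we obtain a map $\Pi\to\mathcal F$.

After composing with $\mathbf t:X\to\Pi$, the same homotopy has a second lift with the same start, namely $\varphi_{x,s}^*\zeta$. The end maps of the two lifts are homotopic in $\mathcal F$. So $x\mapsto\xi_x\in\mathcal P(M)$ factors up to homotopy through the contractible space $\Pi$, and is null-homotopic.

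A formal Legendrian embedding is a smooth embedding together with a homotopy of its velocity, through nowhere-zero fields, to a field tangent to the contact planes. By homotopy lifting, equip each family $\gamma^c_{t,s}$ with such data over $P_{|c|}\times[0,1]$, starting from the constant homotopy at $s=1$.

These knots avoid the surgery tubes around $A$, so we may regard them as lying in $S^3$. Letting $s$ decrease from $1$ to $0$ deforms the family $L_x$ through formal Legendrian links. At $s=0$ the underlying link is constant, and the formal data factor through $\Pi$. So this family is null-homotopic too. This completes the proof of the theorem. ∎

**Remark.** The theorem gives retracts and does not compute the whole homotopy type. The construction uses essential tori in $M$ and several components in $L$. I do not know whether $M$ can be taken hyperbolic, or whether $L$ can be taken to be a knot.
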